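\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{pr}{Proposition}[section]
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bw}{\mathbf{w}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Decorrelation and Minami estimates at all energies]{Decorrelation and Minami estimates at all energies for lattice random Schr\"odinger operators with finite-rank perturbations}
\author{Claude}
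\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local eigenvalue statistics at any finite number of distinct energies in the localization region are asymptotically independent, in every dimension, for the Anderson model on $\Z^d$, for polymer and matrix-valued models, and for alloy-type models whose single-site potential has nonzero mean. This removes the condition $|E-E'|>4d$ of Hislop, Krishna, and Shirley, and the condition $|E-E'|>2d$ of Klopp. The energies may approach each other, as long as their distances are large compared with the inverse volume. For scalar models the limits are Poisson processes and the localized eigenvalues are simple. These results follow from an $n$-level decorrelation estimate and a Minami estimate, both of optimal order in the volume and in the lengths of the intervals. The two estimates hold throughout the spectrum and require neither localization nor monotonicity.
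\end{abstract}

\maketitle
\tableofcontents

\section{Statement of the problem and results}\label{sec:intro}

We study the joint distribution of the eigenvalues near several energies for the operators
\begin{equation}\label{eq:model}
H^\omega=\Delta\otimes A+V_\omega\otimes I,\qquad V_\omega=\sum_{w\in\cJ}\omega_w a_w,\qquad a_w:=a(\cdot-w).
\end{equation}
Here $(\Delta u)(x)=\sum_{|y-x|_1=1}u(y)$ on $\ell^2(\Z^d)$, $d\ge1$, the matrix $A$ is hermitian and positive definite, and $\cJ\subset\Z^d$ is a sublattice of finite index. The random variables $\omega_w$ are independent, with a common bounded density $\rho$ supported in $[-M,M]$. The single-site potential $a:\Z^d\to\R$ has finite support and satisfies
\begin{equation}\label{eq:unity}
\sum_{w\in\cJ}a_w\equiv1 .
\end{equation}
It may change sign. Let $\mathcal T$ be the set of eigenvalues of $A$ and $m_\tau$ the multiplicity of $\tau\in\mathcal T$. Then $H^\omega$ is the direct sum over $\tau\in\mathcal T$ of $m_\tau$ copies of
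\[
H^\tau:=\tau\Delta+V_\omega ,
\]
all with the same potential. The model is called scalar if $A$ is the number $1$.

The Anderson model is the scalar model with $\cJ=\Z^d$ and $a=\delta_0$. In a polymer model, $a$ is the characteristic function of a cube, or of any other fundamental domain of $\cJ$. The choice $a=\delta_0$ with a general $A$ gives the matrix-valued model. For an alloy-type model, $\cJ=\Z^d$, and after rescaling the $\omega_w$ condition \eqref{eq:unity} only asks that $\sum_xa(x)\ne0$. Thus \eqref{eq:model} includes all the examples of Hislop, Krishna, and Shirley \cite{hks}.

Minami \cite{minami} proved that the local eigenvalue statistics of the Anderson model are Poisson in the localization region. Klopp \cite{klopp} proved that the processes at two energies $E\neq E'$ are independent if $d=1$ or $|E-E'|>2d$. Other one-dimensional models were treated by Trinh \cite{trinh} and Shirley \cite{shirley}. For higher rank, Hislop and Krishna \cite{hk} showed that the limit points are compound Poisson, and the main theorem of \cite{hks} gives independence if $|E-E'|>4d$. The preprint \cite{krishna} states independence for all $E\ne E'$ for models that satisfy a Minami estimate. Its argument applies that estimate to the union of the two windows around $E$ and $E'$. The Minami estimate concerns a single interval, and the bound for the union is the decorrelation estimate itself. We therefore regard the question as left open there.

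Less is known about the Minami estimate beyond rank one when $d\geq 2$. Tautenhahn and Veseli\'c \cite{tv} proved it for alloy-type models when the Fourier transform of $a$ has no zeros and $\rho\in W^{2,1}$. For cubic polymers, Herschenfeld and Hislop \cite{hh} used the method of Dietlein and Elgart \cite{de} to obtain a weak Minami estimate, Poisson statistics, and simplicity near the band edges. They list the extension to the whole localization region as an open problem. Naboko, Nichols, and Stolz \cite{nns} proved simplicity for polymers of certain shapes.

\subsection{Asymptotic independence and decorrelation estimates}

We write $|x|$ for the sup norm, $\Lambda_R(x):=\{y\in\Z^d:|y-x|\le R\}$, and $\Lambda_R:=\Lambda_R(0)$. A box is a product of intervals of integers. The restriction of $H^\tau$ to $\ell^2(\Lambda)$ is $H^\tau_\Lambda:=\chi_\Lambda H^\tau\chi_\Lambda$. We denote its Green's function by $G^\tau_\Lambda$, its ordered eigenvalues by $E^\tau_j$, and the number of its eigenvalues in $I$ by $X^\tau_\Lambda(I)$. The local eigenvalue statistics of $H^\tau$ and of $H^\omega$ at $E$ are the point processes
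\[
\xi^\tau_{L,E}(I):=X^\tau_{\Lambda_L}\big(E+|\Lambda_L|^{-1}I\big),\qquad \xi_{L,E}:=\sum_{\tau\in\mathcal T}m_\tau\,\xi^\tau_{L,E}.
\]
The density of states measure of $H^\tau$ is $\mathcal N^\tau(I):=[\Z^d:\cJ]^{-1}\,\E\Tr\big(a_0\chi_I(H^\tau)\big)$.

\begin{defn}\label{def:loc}
An energy belongs to $\Sigma_{\rm loc}$ if it has a neighborhood $U$ such that, for every $p>0$, there is a constant $C_p$ with
\begin{equation}\label{eq:loc}
\E\,|G^\tau_{\Lambda_\ell(x)}(x,y;z)|\le C_p\,\ell^{-p}(\im z)^{-1}
\end{equation}
whenever $\tau\in\mathcal T$, $|x-y|=\ell\ge1$, $\re z\in U$, and $0<\im z\le1$.
\end{defn}

Since $|G|\le(\im z)^{s-1}|G|^s$ for $0<s<1$, this bound follows from exponential decay of fractional moments, and so from the criteria of \cite{asfh} that are assumed in \cite{hks,klopp}. Our main result is the following.

\begin{thm}\label{thm:indep}
Let $E^1_L,\dots,E^n_L$ lie in a fixed compact subset of $\Sigma_{\rm loc}$ and satisfy
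\begin{equation}\label{eq:sep}
|\Lambda_L|\,|E^k_L-E^l_L|\to\infty\quad\text{as }L\to\infty,\qquad k\ne l .
\end{equation}
Every sequence $L\to\infty$ has a subsequence along which the processes $\xi^\tau_{L,E^k_L}$, for $\tau\in\mathcal T$ and $1\le k\le n$, converge jointly in distribution. Every such limit is a family of independent Poisson processes. In particular, the limits of $\xi_{L,E^1_L},\dots,\xi_{L,E^n_L}$ are independent, and they are Poisson processes if the model is scalar.

If $E^k_L=E^k$ does not depend on $L$ and the distribution function of each $\mathcal N^\tau$ has a derivative $n^\tau(E^k)$ at each $E^k$, then the whole sequence converges, and the intensities are $n^\tau(E^k)\,ds$.
\end{thm}

Condition \eqref{eq:sep} holds for any fixed distinct energies. It cannot be weakened: if $|\Lambda_L|(E^k_L-E^l_L)$ has a finite limit, the two limit processes are translates of each other. Theorem \ref{thm:indep} rests on two finite-volume estimates, in which no localization is assumed. The constants depend only on the model and on $n$.

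\begin{thm}[Decorrelation estimate]\label{thm:decor}
For each $n\geq 2$ there are constants $C,\kappa,L_0$ with the following property. Let $\Lambda$ be a box with all sides at least $L_0$, let $\tau_1,\dots,\tau_n\in\mathcal T$, and let $0<\gamma\le1$. Let $I_1,\dots,I_n$ be bounded intervals with $\dist(I_k,I_l)\ge\gamma$ whenever $k\ne l$ and $\tau_k=\tau_l$. Then
\begin{equation}\label{eq:decor}
\E\Big\{\prod_{k=1}^nX^{\tau_k}_\Lambda(I_k)\Big\}\le C\gamma^{-\kappa}\prod_{k=1}^n\big(|I_k|\,|\Lambda|\big).
\end{equation}
\end{thm}

\begin{thm}[Minami estimate]\label{thm:minami}
There are constants $C,L_0$ such that, for every box $\Lambda$ with all sides at least $L_0$, every $\tau\in\mathcal T$, and all bounded intervals $I\subset J$,
\begin{equation}\label{eq:minami}
\E\big\{X^\tau_\Lambda(I)\,(X^\tau_\Lambda(J)-1)\big\}\le C\,|I|\,|J|\,|\Lambda|^2 .
\end{equation}
\end{thm}

Fix $E\ne E'$ and bounded intervals $I,J$. By Theorem \ref{thm:decor}, for large $L$ and all $\ell\ge L_0$, the restriction of $H^\omega$ to $\Lambda_\ell$ has eigenvalues in both $E+L^{-d}I$ and $E'+L^{-d}J$ with probability at most $C(\ell/L)^{2d}$. This is the order of the product of the two Wegner bounds. The order of \eqref{eq:decor} in $|I_k|$ and $|\Lambda|$ is optimal, as one sees by summing over partitions of fixed intervals of positive density of states measure. Aizenman and Warzel \cite{aw} showed that a bound of this form fails for a system of two sites, and asked whether the singularity is smoothed out in larger systems. Theorem \ref{thm:decor} shows that it is, for boxes in $\Z^d$ and separated intervals.

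We do not know whether the factor $\gamma^{-\kappa}$ can be removed. The proofs use that the hopping is between nearest neighbors and that the perturbations are multiplication operators of finite rank. They do not cover continuum models or nondiagonal projections.

\subsection{Contents}

As in \cite{aw,klopp,hks}, we use eigenvalues as coordinates in the probability space. Section \ref{sec:average} contains the resulting averaging estimates. They lose their strength when the gradients of the eigenvalues are almost linearly dependent. The main new step, in section \ref{sec:gradients}, shows that dependence up to an error $\delta$ forces a local event of probability $O(\delta^N)$, for any $N$. This event does not involve the variables used for averaging, so the two bounds multiply. Theorems \ref{thm:decor} and \ref{thm:minami} are proved in this way in section \ref{sec:proofs}. We prove Theorem \ref{thm:indep} in section \ref{sec:indep} and determine the multiplicity of the eigenvalues in section \ref{sec:mult}.

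Throughout, $m:=|\supp a|$, and $r\ge1$ is an integer with $\supp a\subset\Lambda_r$. All spectra lie in $[-E_*,E_*]$, where $E_*:=2d\|A\|+M\|a\|_1$.

\section{Averaging estimates for eigenvalues}\label{sec:average}

In this section $\Lambda\subset\Z^d$ is any finite set. The matrices $H^\tau_\Lambda$ depend on the $\omega_w$ with $w\in\cJ_\Lambda:=\{w\in\cJ:\Lambda\cap\supp a_w\ne\emptyset\}$, and $|\cJ_\Lambda|\le m|\Lambda|$. We write $\partial_w$ for $\partial/\partial\omega_w$.

\subsection{Derivatives of the eigenvalues}

Let $\Omega_\Lambda\subset\R^{\cJ_\Lambda}$ be the set on which each $H^\tau_\Lambda$ has its maximal number of distinct eigenvalues. The number of distinct eigenvalues is the rank of the matrix $(\Tr (H_\Lambda^\tau)^{i+j})_{0\le i,j<|\Lambda|}$. Hence $\Omega_\Lambda$ is the complement of a proper algebraic set, so it is open and has full measure. On $\Omega_\Lambda$ the multiplicities are locally constant, and each $E^\tau_j$ and its eigenprojection $\Pi$ are analytic. Differentiation of $H^\tau_\Lambda\Pi=E^\tau_j\Pi$ gives $\Pi a_w\Pi=(\partial_wE^\tau_j)\Pi$. With \eqref{eq:unity}, we get for any normalized eigenvector $u$ of $E_j^\tau$
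\begin{equation}\label{eq:fh}
\partial_wE^\tau_j=\langle u,a_wu\rangle,\qquad\sum_w\partial_wE^\tau_j=1,\qquad 1\le\|\nabla E^\tau_j\|_1\le\|a\|_1 .
\end{equation}
Some $\Pi a_w\Pi$ is therefore a nonzero multiple of $\Pi$, so all multiplicities on $\Omega_\Lambda$ are at most $m$.

\subsection{Averaging over several random variables}

We use Milnor's bound \cite{milnor}: a system of real polynomial equations of degree at most $k$ in $\R^n$ has at most $k(2k-1)^{n-1}$ isolated solutions. The first lemma is a finite-rank version of the multiparameter averaging of \cite{aw}. A similar count of solutions appears in \cite{hks}.

\begin{lemma}\label{lem:av1}
Let $w_1,\dots,w_n\in\cJ_\Lambda$ be distinct, and let $Z\ge0$ be a random variable that does not depend on $\omega_{w_1},\dots,\omega_{w_n}$. For all $\tau_k\in\mathcal T$ and bounded intervals $I_k$,
\[
\E\Big\{Z\sum_{j_1,\dots,j_n}\big|\det(\partial_{w_l}E^{\tau_k}_{j_k})_{k,l}\big|\prod_{k}\chi_{I_k}(E^{\tau_k}_{j_k})\Big\}\le C\,\E\{Z\}\prod_k|I_k| .
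\]
\end{lemma}

\begin{proof}
Fix all variables except $s=(\omega_{w_1},\dots,\omega_{w_n})$, and work in the corresponding section of $\Omega_\Lambda$. By the area formula, the Lebesgue integral of the sum equals $\int_{I_1\times\dots\times I_n}\nu(e)\,de$. Here $\nu(e)$ counts the $(s,j_1,\dots,j_n)$ for which $E^{\tau_k}_{j_k}=e_k$ for all $k$ and the Jacobian is nonzero. Near such an $s$, the equation $\det(H^{\tau_k}_\Lambda-e_k)=0$ is equivalent to $E^{\tau_k}_{j_k}=e_k$. Thus $s$ is an isolated solution of $n$ polynomial equations of degree at most $nm$. Each $s$ is counted at most $m^n$ times. So $\nu(e)$ is bounded in terms of $m$ and $n$, and it remains to bound the density of $s$ by $\|\rho\|_\infty^n$.
\end{proof}

The case $n=1$ gives, for integrable Borel functions $f$, the Wegner estimates
\begin{equation}\label{eq:wegner}
\E\big|\Tr\big(a_wf(H^\tau_\Lambda)\big)\big|\le C\|f\|_1,\qquad \E\big|\Tr f(H^\tau_\Lambda)\big|\le C|\Lambda|\,\|f\|_1 .
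\end{equation}
It also gives the extended Minami estimate, by the argument of \cite{cgk,hk}. A change of $\omega_w$ changes $X^\tau_\Lambda(J)$ by at most $m$, so $(X^\tau_\Lambda(J)-m)_+\le Z_w:=\int X^\tau_\Lambda(J)\rho(\omega_w)\,d\omega_w$. Moreover, $X^\tau_\Lambda(I)\le\sum_{w,j}|\partial_wE^\tau_j|\chi_I(E^\tau_j)$. Lemma \ref{lem:av1} and \eqref{eq:wegner} yield
\begin{equation}\label{eq:ext}
\E\big\{X^\tau_\Lambda(I)\,(X^\tau_\Lambda(J)-m)_+\big\}\le C|I|\,|J|\,|\Lambda|^2 .
\end{equation}

To replace $m$ by $1$, we must also average matrix elements between different eigenvectors. Fix $\tau$, omit it from the notation, and set
\[
W^{w,y}_j:=(\partial_wE_j)\,a_y-(\partial_yE_j)\,a_w,\qquad Q:=\chi_J(H_\Lambda).
\]

\begin{lemma}\label{lem:av2}
Let $w\ne y$ belong to $\cJ_\Lambda$, and let $Z\ge0$ not depend on $\omega_w,\omega_y$. For all bounded intervals $I,J$,
\[
\E\Big\{Z\sum_j\chi_I(E_j)\,\|QW^{w,y}_jQ\|\Big\}\le C\,\E\{Z\}\,|I|\,|J| .
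\]
\end{lemma}

\begin{proof}
1. By \eqref{eq:wegner} we may assume $|J|>0$. Fix all variables except $s=(\omega_w,\omega_y)$. Choose $z$ with $\re z\in J$ and $\im z=|J|$. Let $G=(H_\Lambda-z)^{-1}$, and let $G_0$ be its value at $s=0$. Let $P$ be the projection onto the sites of $\Lambda$ in $\supp a_w\cup\supp a_y$. By the resolvent identity, $G-G_0$ belongs to the space $\mathcal V$ of matrices $G_0PBPG_0$, with $B$ arbitrary. This space has real dimension at most $8m^2$, and its elements have rank at most $2m$.

Let $h_i(s)$ be the coordinates of $G-G_0$ in an orthonormal basis of $\mathcal V$ for the real Hilbert--Schmidt inner product. Then $|h_i|\le2\sqrt{2m}/|J|$. By Cramer's rule, $h_i$ is a quotient of real polynomials in $s$ of degree at most $4m$, with denominator $|\det(H_\Lambda-z)|^2>0$. The count in the proof of Lemma \ref{lem:av1} applies to the map $s\mapsto(E_j,h_i)$ and gives
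\begin{equation}\label{eq:area}
\int\sum_j\chi_I(E_j)\,\big|\partial_wE_j\,\partial_yh_i-\partial_yE_j\,\partial_wh_i\big|\,ds\le C\,|I|/|J| .
\end{equation}

2. Since $\partial_wG=-Ga_wG$, the Jacobians in \eqref{eq:area} are the coordinates of $-GW^{w,y}_jG\in\mathcal V$. Also $\|(H_\Lambda-z)Q\|^2\le2|J|^2$, so
\[
\|QW^{w,y}_jQ\|\le2|J|^2\,\|GW^{w,y}_jG\|_{\rm HS}.
\]
The lemma follows by summing \eqref{eq:area} over $i$ and integrating over the remaining variables.
\end{proof}

\section{Estimates on almost dependent gradients}\label{sec:gradients}

Fix $n\ge1$ and $\tau_1,\dots,\tau_n\in\mathcal T$. For $\bE=(E_1,\dots,E_n)\in[-E_*,E_*]^n$, let
\[
g(\bE):=\min\big(\{1\}\cup\{|E_k-E_l|:k\ne l,\ \tau_k=\tau_l\}\big).
\]
We consider $\C^n$-valued functions $\psi=(u_1,\dots,u_n)$, with pointwise Euclidean norm $|\psi|$, and the system
\begin{equation}\label{eq:system}
(\tau_k\Delta+V_\omega-E_k)u_k=0,\qquad k=1,\dots,n .
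\end{equation}
We call the sets $\{x:x_1=j\}$ layers. The system is equivalent to the recursion
\begin{equation}\label{eq:rec}
u_k(x+e_1)=\frac{E_k-V_\omega(x)}{\tau_k}\,u_k(x)-u_k(x-e_1)-\sum_{i=2}^d\big(u_k(x+e_i)+u_k(x-e_i)\big),
\end{equation}
which determines $\psi$ on a layer from its values on the two preceding layers. Finally, we set
\begin{equation}\label{eq:q}
q_w(\psi):=\sum_{k=1}^n\sum_xa_w(x)\,u_k(x)^2 .
\end{equation}
There is no complex conjugation in \eqref{eq:q}. If $u_k=\sqrt{c_k}\,\varphi_k$, with $c_k\in\R$ and real normalized eigenvectors $\varphi_k$, then $q_w(\psi)=\sum_kc_k\partial_wE_k$ by \eqref{eq:fh}. Our aim is to show that the $q_w(\psi)$ are rarely all small.

\subsection{Constant potential in a half-space}

\begin{lemma}\label{lem:half}
There is a $\lambda_0$, depending only on $a$ and $d$, with the following property. Let $\lambda_1,\dots,\lambda_n\ge\lambda_0$ be distinct, and let $h\in\Z$. Suppose that $\psi$ is defined on $\{x_1\ge h\}$, has finite support on the layers $h$ and $h+1$, and satisfies $\Delta u_k=\lambda_ku_k$ on $\{x_1>h\}$. If $q_w(\psi)=0$ for all $w\in\cJ$ with $w_1\ge h+r$, then $\psi=0$.
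\end{lemma}

\begin{proof}
1. Let $d=1$. Then $u_k(x)=c_k^+\mu_k^x+c_k^-\mu_k^{-x}$, where $\mu_k>1$ and $\mu_k+\mu_k^{-1}=\lambda_k$. Hence
\[
q_w(\psi)=\text{const}+\sum_{k,\pm}(c_k^\pm)^2\Big(\sum_ya(y)\mu_k^{\pm2y}\Big)\mu_k^{\pm2w}.
\]
A nonzero Laurent polynomial has finitely many zeros, so the inner sums are nonzero if $\lambda_0$ is large. Distinct real exponentials are linearly independent on an infinite arithmetic progression. Thus all $c_k^\pm$ vanish.

\medskip\noindent
2. Let $d\ge2$ and write $x=(j,x')$. Multiply $\psi$ by $(-1)^{x_2+\dots+x_d}$, which leaves $q_w(\psi)$ unchanged. The finite sums $\hat u_k(j,\eta):=\sum_{x'}u_k(j,x')e^{\eta\cdot x'}$ then satisfy a three-term recursion in $j$, whose solution is
\[
\hat u_k(j,\eta)=c_k^+(\eta)\mu_k(\eta)^j+c_k^-(\eta)\mu_k(\eta)^{-j},\qquad\mu_k+\mu_k^{-1}=\lambda_k+2\sum_{i=2}^d\cosh\eta_i,\quad|\mu_k|>1 .
\]
For large $\lambda_0$, the functions $\mu_k$ and $c_k^\pm$ are analytic near $\R^{d-1}$ and on $\{|\re\eta|<1\}$.

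Suppose $\psi\ne0$. We discard the components that vanish identically and assume that $\lambda_1$ is the largest of the remaining $\lambda_k$. We claim that $c_1^+\not\equiv0$ on $\R^{d-1}$. Otherwise $\hat u_1(j,\eta)=\mu_1(\eta)^{h-j}\hat u_1(h,\eta)$. Since $\mu_1(\eta)\ge e^{|\eta|}$ for real $\eta$, this tends to zero as $|\eta|\to\infty$ once $j$ is large. A finite sum of real exponentials that tends to zero in every direction is zero. So $\hat u_1(h,\cdot)=0$, and then $u_1=0$, a contradiction.

Next let $\hat a(\eta):=\sum_ya(y)\mu_1(\eta)^{2y_1}e^{-2\eta\cdot y'}$. Fix a real $\eta^0$, depending only on $a$, at which the coefficient of the highest power of $\mu_1$ is nonzero. For large $\lambda_0$ we have $\hat a(\eta^0)\ne0$. By analyticity, there are arbitrarily small real $\eta$ with $c_1^+(\eta)\hat a(\eta)\ne0$.

\medskip\noindent
3. For real $\eta$, the function $\theta\mapsto|\mu_k(\eta+i\theta)|$ on the torus is even. When $\eta=0$ it attains its maximum only at $\theta=0$, and this maximum is nondegenerate. The same is therefore true for small $\eta$. Fix such an $\eta$ with $c_1^+(\eta)\hat a(\eta)\ne0$. We have
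\[
u_k(j,x')=(2\pi)^{1-d}\int_{[-\pi,\pi]^{d-1}}\hat u_k(j,\eta+i\theta)\,e^{-(\eta+i\theta)\cdot x'}\,d\theta .
\]
For $k\ne1$ this is $O(\mu_k(\eta)^je^{-\eta\cdot x'})$, and $\mu_k(\eta)<\mu_1(\eta)$. Let $j\to\infty$ with $x'-j\nabla\log\mu_1(\eta)$ bounded. Rescaling $\theta$ by $\sqrt j$ and using dominated convergence, we obtain
\[
u_1(j,x')=(c+o(1))\,j^{(1-d)/2}\mu_1(\eta)^je^{-\eta\cdot x'},
\]
where $c$ is a positive multiple of $c_1^+(\eta)$. Since $\cJ$ has finite index, it contains a sequence of points $w$ with $w_1\to\infty$ and $w'-w_1\nabla\log\mu_1(\eta)$ bounded. Along this sequence,
\[
q_w(\psi)=\big(c^2\hat a(\eta)+o(1)\big)\,w_1^{1-d}\mu_1(\eta)^{2w_1}e^{-2\eta\cdot w'} .
\]
This is eventually nonzero, contrary to the hypothesis.
\end{proof}

\subsection{An estimate in a cube of fixed size}

Let $b\ge10r$ be an integer, to be chosen below. For $x\in\Z^d$ put
\[
S_x:=\cJ\cap\Lambda_b(x),\qquad\mathcal D_x:=\big\{y\in\Lambda_{4b}(x):y_1-x_1\in\{-2b-1,-2b\}\big\}.
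\]
Let $\varpi$ be the list consisting of $\bE$, the values of $\psi$ on $\mathcal D_x$, and the $\omega_w$ with $w\in\cJ\cap\Lambda_{5b}(x)\setminus S_x$. We call $\varpi$ admissible if $|E_k|\le E_*$, $|\psi|\le2$ on $\mathcal D_x$, and these $\omega_w$ lie in $[-M,M]$. The recursion \eqref{eq:rec} defines $\psi$ on $\Lambda_b(x)$ as a polynomial in $\varpi$ and $\omega_{S_x}:=(\omega_w)_{w\in S_x}$. Hence
\[
F_x(\omega_{S_x};\varpi):=\sum_{w\in\cJ\cap\Lambda_{b-r}(x)}|q_w(\psi)|^2
\]
is a polynomial in $\omega_{S_x}$ and in the real and imaginary parts of $\varpi$. We write $\P_{S_x}$ for probability with respect to $\omega_{S_x}$ at fixed $\varpi$.

\begin{lemma}\label{lem:local}
There exist $b$, $C$, $\kappa_0\ge1$, and $\theta_0>0$ such that, for all $x$, all $\epsilon,\beta\in(0,1]$, and all admissible $\varpi$ with $g(\bE)\ge\beta$,
\[
\P_{S_x}\{|\psi(x)|\ge\beta\ \text{and}\ F_x\le\epsilon\}\le C(\epsilon\beta^{-\kappa_0})^{\theta_0}.
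\]
\end{lemma}

\begin{proof}
There are finitely many $x$ modulo $\cJ$. It thus suffices to prove the bound for one $x$ and every sufficiently large $b$.

\medskip\noindent
1. We first choose $b$. Fix $t$ so large that, for all $\bE\in[-E_*,E_*]^n$, the numbers $\lambda_k=(E_k+t)/\tau_k$ are at least $\lambda_0$ and satisfy $\lambda_k\ne\lambda_l$ when $\tau_k\ne\tau_l$. They are then distinct if $g(\bE)>0$. Let $h=x_1+4r$. For data $\phi$ on the layers $h,h+1$ with support in $\Lambda_{9r}(x)$, let $\Psi$ be the solution of \eqref{eq:rec} on $\{y_1\ge h\}$ with the constant potential $-t$. Each $q_w(\Psi)$ with $w_1\ge h+r$ is a polynomial in the finitely many variables $(\phi,\bE)$. By Hilbert's basis theorem, the ideal they generate is generated by those with $w$ in a finite set $\mathcal W$. Lemma \ref{lem:half} now gives
\begin{equation}\label{eq:finite}
g(\bE)>0\ \text{ and }\ q_w(\Psi)=0\text{ for all }w\in\mathcal W\quad\Longrightarrow\quad\phi=0 .
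\end{equation}
Let $h'=r+\max_{w\in\mathcal W}w_1$. On the layers $h,\dots,h'$, all the functions $\Psi$ are supported in one finite set. We take $b$ so large that $\Lambda_{b-r}(x)$ contains this set and $\mathcal W$.

\medskip\noindent
2. In this step and the next we prove that
\begin{equation}\label{eq:claim}
F_x(\,\cdot\,;\varpi)\equiv0\ \text{ and }\ g(\bE)>0\quad\Longrightarrow\quad\psi(x)=0\text{ for all }\omega_{S_x}\in\R^{S_x}.
\end{equation}
Extend the data on $\mathcal D_x$ by zero to the two full layers, and set $\omega_w=0$ outside $\Lambda_{5b}(x)$. Then \eqref{eq:rec} defines $\psi$ on a half-space, with the same values on $\Lambda_b(x)$ as before. By \eqref{eq:unity}, there is a $v\in\cJ$ with $x\in T:=\supp a_v$. Note that $T\subset\Lambda_{2r}(x)$.

Assume the hypotheses of \eqref{eq:claim}, and suppose that $\psi(x)\ne0$ for some $\omega_{S_x}$. We change this configuration in two ways. First, we set $\omega_w=-t$ for all $w\in S_x$ with $w_1>x_1+3r$. This does not affect $\psi(x)$, and it gives $V_\omega=-t$ on $\Lambda_{b-r}(x)\cap\{y_1>h\}$. Second, we add one small constant to all the other $\omega_w$ with $w\in S_x$. This shifts $V_\omega$ on $\Lambda_{2r}(x)$ by that constant. We choose it so that $\psi(x)$ remains nonzero and
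\begin{equation}\label{eq:hole}
E_k\text{ is not an eigenvalue of }H^{\tau_k}_{\Lambda_{2r}(x)\setminus T},\qquad k=1,\dots,n .
\end{equation}

\noindent
3. Call the resulting configuration $\omega$, and replace $\omega_v$ by $\omega_v+s$. Only finitely many layers meet $T$, so the solution is a polynomial $\sum_{i=0}^ps^i\psi^{(i)}$ with $\psi^{(p)}\ne0$. The coefficient of $s^{p+1}$ in \eqref{eq:system} gives $a_v\psi^{(p)}=0$, so $\psi^{(p)}$ vanishes on $T$. Since $\psi^{(0)}(x)\ne0$, we have $p\ge1$. The coefficient of $s^p$ shows that $\psi^{(p)}$ solves \eqref{eq:system} outside $T$. By \eqref{eq:rec}, $\psi^{(p)}$ vanishes for $y_1\le x_1-2r$ and has finite support on each layer. Its restriction $\phi$ to the layers $h,h+1$ is supported in $\Lambda_{9r}(x)$.

We show that $\phi\ne0$. If $\phi=0$, then $\psi^{(p)}$ vanishes on all later layers, and so has finite support. Let $y$ maximize one of the functions $\pm(y_i-x_i)$ on this support. If the maximum exceeded $2r$, the equation at $y\pm e_i\notin T$ would give $\psi^{(p)}(y)=0$. So $\psi^{(p)}$ is supported in $\Lambda_{2r}(x)\setminus T$, and any nonzero component contradicts \eqref{eq:hole}.

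By the choice of $b$ and induction on the layers, $\psi^{(p)}$ agrees on the layers $h,\dots,h'$ with the function $\Psi$ defined by $\phi$. For $w\in\mathcal W$, the number $q_w(\psi^{(p)})$ is the coefficient of $s^{2p}$ in $q_w(\psi)$, and this is zero because $F_x\equiv0$. This contradicts \eqref{eq:finite} and proves \eqref{eq:claim}.

\medskip\noindent
4. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{bcr} states that if $f_1,f_2$ are continuous semialgebraic functions on a compact semialgebraic set, and $f_2=0$ wherever $f_1=0$, then $|f_2|^k\le C|f_1|$ for some $C$ and some integer $k\ge1$. We apply it on the set of $(\omega_{S_x},\varpi)$ with $\omega_{S_x}\in[-M,M]^{S_x}$ and $\varpi$ admissible. We take $f_2=g(\bE)|\psi(x)|$, and for $f_1$ the largest modulus $\|F_x\|$ of a coefficient of $F_x(\,\cdot\,;\varpi)$. If the event in the lemma is not empty, it follows that $\|F_x\|\ge c\beta^{\kappa_0}$ with $\kappa_0=2k$.

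By the Remez-type inequality of \cite{bg}, a nonzero polynomial $F$ of degree at most $k'$ satisfies $|F|\le\epsilon'\|F\|$ on a subset of $[-M,M]^{S_x}$ of measure at most $C(\epsilon')^{1/k'}$, where $C$ depends only on $k'$, $M$, and $|S_x|$. Since $\rho$ is bounded, the lemma follows.
\end{proof}

\subsection{The key probability estimate}

The exponent $\theta_0$ may be very small. We obtain an arbitrary power by using many cubes in succession. The union bound over discretized boundary data below is in the spirit of Ding and Smart \cite{ds}. The propagation of a large value of a solution, in step 1 and again in Lemma \ref{lem:good}, is the cone property used, for example, in \cite{lz}. Set
\[
\sigma:=(2\kappa_0)^{-2d}.
\]

\begin{defn}\label{def:bad}
Fix an integer $R>r$ and a number $K\ge1$. For $x\in\Z^d$, $Y\subset\cJ$, and $0<\delta\le1$, let $\cB(x,Y,\delta)$ be the set of $\omega\in[-M,M]^{\cJ}$ with the following property. There are a configuration $\omega'\in[-M,M]^{\cJ}$ equal to $\omega$ outside $Y$, energies $\bE\in[-E_*,E_*]^n$ with $g(\bE)\ge\delta^\sigma$, and a function $\psi:\Lambda_R(x)\to\C^n$ such that
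\begin{enumerate}
\item[(a)] $|\psi|\le1$ on $\Lambda_R(x)$, and $|\psi(x)|\ge1/K$;
\item[(b)] $|q_w(\psi)|\le\delta$ for all $w\in\cJ\cap\Lambda_{R-r}(x)$;
\item[(c)] $|(\tau_k\Delta+V_{\omega'}-E_k)u_k|\le\delta$ on $\Lambda_{R-1}(x)$ for all $k$.
\end{enumerate}
\end{defn}

This event is compact, being a projection of a compact set. It does not depend on the $\omega_w$ with $w\in Y$.

\begin{pr}\label{prop:key}
Let $N\ge1$. If $R$ is large enough, depending on $N$ but not on $K$, then there is a constant $C=C(N,R,K)$ such that
\[
\P\{\cB(x,Y,\delta)\}\le C\delta^N\qquad\text{for all }x\in\Z^d,\ |Y|\le N,\ 0<\delta\le1 .
\]
\end{pr}

\begin{proof}
The event shrinks as $R$ grows, so we may take $R=(2d+1)R_1$ with $R_1$ a large integer. We may also assume that $\delta$ is small in terms of $N,R,K$. In this proof, $C_1$ denotes constants that may depend on $N,R,K$, while $c$ and $C$ do not depend on them. Let $\omega\in\cB(x,Y,\delta)$, and let $\omega',\bE,\psi$ be as in the definition.

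\medskip\noindent
1. We select a level of precision. For $i=0,\dots,2d$, let
\[
\epsilon_i:=\delta^{(2\kappa_0)^{-i}},\qquad Q_i:=\Lambda_{R-iR_1}(x),\qquad N_i:=\#\{y\in Q_i:|\psi(y)|\ge\epsilon_i\}.
\]
The $\epsilon_i$ increase from $\delta$ to $\delta^\sigma$, and the $N_i$ are nonincreasing. By (c) at $y+e_1$, there is a site $z\neq y$ with $|z-y-e_1|_1\le1$ and $|\psi(z)|\ge c|\psi(y)|-C\delta$. It satisfies $z_1>y_1$ and $|z-y|\le2$. Iterating from $x$ and using (a), we find $N_{2d}\ge R_1/2$ for small $\delta$. On the other hand, $N_0\le CR_1^d$. For large $R_1$ there is therefore an $i<2d$ with $N_i\le R_1^{1/2}N_{i+1}$, since otherwise $N_0\ge R_1^{d+1}/2$. Put
\[
\epsilon:=\epsilon_i,\qquad\beta:=\epsilon_{i+1}/2,\qquad\nu:=N_{i+1}\ge R_1/2 .
\]

For large $R_1$, the cube $Q_i$ contains at least $R_1/4$ disjoint shells $\Gamma=\Lambda_\varrho(x)\setminus\Lambda_{\varrho-2}(x)$ at distance more than $5b$ from $Q_{i+1}$. For one of them, the set $\Gamma_0:=\{y\in\Gamma:|\psi(y)|\ge\epsilon\}$ satisfies
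\[
|\Gamma_0|\le4N_i/R_1\le4\nu R_1^{-1/2}.
\]
Among the $\nu$ sites counted by $N_{i+1}$, choose a set $\mathcal X$ of at least $c\nu$ sites that are at distance more than $6b$ from each other and more than $b$ from $Y$. This is possible with $c=\frac12(12b+1)^{-d}$ once $R_1\ge4N(2b+1)^d$.

\medskip\noindent
2. We discretize. Round the following numbers towards zero to multiples of $\epsilon$: the energies $E_k$, the $\omega'_w$ with $w\in Y$, and the real and imaginary parts of the $u_k$ on $\Gamma$. The rounded values on $\Gamma\setminus\Gamma_0$ are zero. We call the list of $i,\nu,\Gamma,\Gamma_0,\mathcal X$ and the rounded numbers a \emph{pattern}. For given $i$ and $\nu$, the number of patterns that can arise is at most
\begin{equation}\label{eq:entropy}
C_1\,\epsilon^{-8n\nu R_1^{-1/2}-n-N}.
\end{equation}

A pattern and a configuration $\omega$ define a function $\tilde\psi$ on $\Lambda_\varrho(x)$ as follows. On $\Gamma$ it takes the rounded values. On $\Lambda_{\varrho-2}(x)$ it is computed layer by layer from \eqref{eq:rec}, using the rounded energies $\tilde\bE$, the rounded variables on $Y$, and $\omega$ outside $Y$. If the pattern comes from $(\omega',\bE,\psi)$, then (a), (c), and induction on the layers give $|\tilde\psi-\psi|\le C_1\epsilon$.

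For $z\in\mathcal X$ we have $\Lambda_{5b}(z)\subset\Lambda_{\varrho-2}(x)$, so $\tilde\psi$ on $\Lambda_b(z)$ is obtained from its values on $\mathcal D_z$ by \eqref{eq:rec}. Let $F_z$ be computed from $\tilde\psi$. By (b), $F_z\le C_1\epsilon^2$. Recall that $\epsilon=\epsilon_{i+1}^{2\kappa_0}$. For small $\delta$ it follows that $g(\tilde\bE)\ge\beta$, and that $\omega$ belongs to each of the events
\[
\mathcal A_z:=\big\{|\tilde\psi|\le2\text{ on }\mathcal D_z,\ |\tilde\psi(z)|\ge\beta,\ F_z\le\epsilon\big\},\qquad z\in\mathcal X .
\]

\noindent
3. Now fix a pattern that can arise, and let $\omega$ be random. Order $\mathcal X$ so that the first coordinate is nondecreasing. The values of $\tilde\psi$ on $\mathcal D_z$ depend only on the $\omega_w$ with $w_1\le z_1-2b+r<z_1-b$. They are thus independent of $\omega_{S_z}$, and of $\omega_{S_{z'}}$ for every later $z'\in\mathcal X$. Moreover, $S_{z'}\cap\Lambda_{5b}(z)=\emptyset$. Hence $\mathcal A_z$ does not depend on $\omega_{S_{z'}}$ for later $z'$. Since $S_z\cap Y=\emptyset$, Lemma \ref{lem:local} shows that the conditional probability of $\mathcal A_z$, given all variables outside $S_z$, is at most
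\[
C(\epsilon\beta^{-\kappa_0})^{\theta_0}\le C\epsilon^{\theta_0/2}.
\]
Integrating over the groups $\omega_{S_z}$ from the last to the first, we get $\P\{\bigcap_z\mathcal A_z\}\le C_1\epsilon^{c\theta_0\nu/2}$.

\medskip\noindent
4. By \eqref{eq:entropy}, the patterns with given $i$ and $\nu$ contribute at most
\[
C_1\,\epsilon^{\nu(c\theta_0/2-8nR_1^{-1/2})-n-N}
\]
to $\P\{\cB(x,Y,\delta)\}$. As $\nu\ge R_1/2$, the exponent is at least $N/\sigma$ when $R_1$ is large. Since $\epsilon\le\delta^\sigma$, the contribution is at most $C_1\delta^N$. There are at most $C_1$ pairs $(i,\nu)$, and none of the conditions on $R_1$ involves $K$.
\end{proof}

\section{Proof of Theorems \ref{thm:decor} and \ref{thm:minami}}\label{sec:proofs}

Functions on $\Lambda$ are extended by zero, and configurations take values in $[-M,M]$.

\subsection{Reduction to cubes of fixed size}

The next lemma takes the place of a localization hypothesis.

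\begin{lemma}\label{lem:good}
Given $n$ and $R$, there are $K,R',L_0$ with the following property. Let $\Lambda$ be a box with all sides at least $L_0$. Let $u$ be a normalized eigenvector of some $H^\tau_\Lambda$, and put $p_w=\langle u,a_wu\rangle$. Let $\delta>0$, and let $\psi:\Lambda\to\C^n$ satisfy
\[
|\psi|\ge|u|,\qquad\sum_x|\psi(x)|^2\le n+1,\qquad\sum_w|q_w(\psi)|\le\delta .
\]
Then there is a set $\mathcal G\subset\cJ_\Lambda$ with $\sum_{w\in\mathcal G}|p_w|\ge\frac12$ such that the following holds. For each $w\in\mathcal G$ there is an $x\in\Lambda_{R'}(w)$ with $\Lambda_R(x)\subset\Lambda$ for which a positive multiple of $\psi$ satisfies {\rm(a)} and {\rm(b)} of Definition \ref{def:bad}.
\end{lemma}

\begin{proof}
1. Let $R'=r+2^{d+2}R$, $L_0=2^{d+3}R$, and $B=4(n+1)|\Lambda_{R'}|$. Let $\mathcal G$ consist of the $w$ with $p_w\ne0$ and
\[
\sum_{x\in\Lambda_{R'}(w)}|\psi(x)|^2\le B|p_w|,\qquad\sum_{y\in\cJ\cap\Lambda_{R'}(w)}|q_y(\psi)|\le B\delta|p_w| .
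\]
Summed over all $w$, the left sides are at most $B/4$ and $B\delta/4$. So the $w$ that violate a given one of the two inequalities have $\sum|p_w|\le\frac14$. Since $\sum_wp_w=1$, we get $\sum_{w\in\mathcal G}|p_w|\ge\frac12$.

\medskip\noindent
2. Let $w\in\mathcal G$. Some $y\in\Lambda\cap\Lambda_r(w)$ has $|u(y)|^2\ge|p_w|/\|a\|_1$. We move this site away from the boundary. If $y\pm e_i\in\Lambda$, the eigenvalue equation there gives a site $z\in\Lambda$ with $|u(z)|\ge c|u(y)|$, $\pm(z_i-y_i)\in\{1,2\}$, and $|z_l-y_l|\le1$ for $l\ne i$. For $i=1,\dots,d$ in turn, make $2^{d-i}R$ such steps towards the face perpendicular to $e_i$ that is farther away at the start of the stage. The later stages change the $i$th coordinate by at most $(2^{d-i}-1)R$. The final site $x$ therefore satisfies $\Lambda_R(x)\subset\Lambda\cap\Lambda_{R'}(w)$ and $|u(x)|^2\ge c_R|p_w|$, with $c_R\in(0,1]$ depending only on $R$ and the model. The function $(B|p_w|)^{-1/2}\psi$ satisfies (a) and (b) with $K=(B/c_R)^{1/2}$.
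\end{proof}

\subsection{The decorrelation estimate}

\begin{proof}[Proof of Theorem \ref{thm:decor}]
There are finitely many choices of $\tau_1,\dots,\tau_n$, so we fix one. Take $R$ from Proposition \ref{prop:key} with $N=n$, and then $K,R',L_0$ from Lemma \ref{lem:good}.

\medskip\noindent
1. For vectors $p^1,\dots,p^n\in\R^{\cJ_\Lambda}$, let $D:=\min\{\|\sum_kc_kp^k\|_1:c\in\R^n,\ \max_k|c_k|=1\}$. We claim that, for every $k_0$ and $w_1$,
\begin{equation}\label{eq:det}
\sum_{w_2,\dots,w_n}\big|\det(p^k_{w_l})_{k,l}\big|\ge|p^{k_0}_{w_1}|\,D^{n-1}.
\end{equation}
This is clear for $n=1$ or $p^{k_0}_{w_1}=0$. Otherwise, subtract multiples of $p^{k_0}$ from the other vectors so that they vanish at $w_1$. The determinant becomes $\pm p^{k_0}_{w_1}$ times the determinant of these $n-1$ vectors at $w_2,\dots,w_n$. Their value of $D$ is at least the original one, and in particular each has norm at least $D$. The claim for $n-1$ vectors, summed over $w_2$, gives \eqref{eq:det}.

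\medskip\noindent
2. Let $\delta_i:=2^{-i}\gamma^{1/\sigma}$ for $i\ge0$. For $\bw=(w_1,\dots,w_n)$ define
\[
\cB_{\bw}(\delta):=\bigcup_{x\in\Lambda_{R'}(w_1)}\cB(x,\{w_1,\dots,w_n\},\delta),\qquad Z_{\bw}:=\delta_0^{1-n}+\sum_{i\ge0}\delta_i^{1-n}\chi_{\cB_{\bw}(\delta_i)} .
\]
The random variable $Z_{\bw}$ does not depend on $\omega_{w_1},\dots,\omega_{w_n}$. By Proposition \ref{prop:key}, $\E\{Z_{\bw}\}\le C\delta_0^{1-n}$.

\medskip\noindent
3. Let $\omega\in\Omega_\Lambda$, and suppose that $E_k:=E^{\tau_k}_{j_k}\in I_k$ for all $k$. Then $g(\bE)\ge\gamma\ge\delta_i^\sigma$. Choose real normalized eigenvectors $\varphi_k$, let $p^k=\nabla E^{\tau_k}_{j_k}$, and let $c$ be a minimizer in the definition of $D$, with $|c_{k_0}|=1$. The function $\psi=(\sqrt{c_k}\,\varphi_k)_k$ solves \eqref{eq:system} in $\Lambda$, and $\sum_w|q_w(\psi)|=D$. If $D\le\delta_i$, we apply Lemma \ref{lem:good} with $u=\varphi_{k_0}$. It gives a set $\mathcal G$ with $\sum_{w\in\mathcal G}|p^{k_0}_w|\ge\frac12$ such that $\omega\in\cB_{\bw}(\delta_i)$ whenever $w_1\in\mathcal G$.

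If $D=0$, then $\omega\in\bigcup_{\bw}\cB_{\bw}(\delta_i)$ for every $i$, and this has probability zero. If $D>0$, then
\begin{equation}\label{eq:pointwise}
1\le2^n\sum_{\bw}Z_{\bw}\,\big|\det(\partial_{w_l}E^{\tau_k}_{j_k})_{k,l}\big| .
\end{equation}
To see this when $D>\delta_0$, sum \eqref{eq:det} over all $w_1$. When $\delta_i/2<D\le\delta_i$, sum it over $w_1\in\mathcal G$.

\medskip\noindent
4. We sum \eqref{eq:pointwise} over the indices $j_1,\dots,j_n$ with $E^{\tau_k}_{j_k}\in I_k$ and take expectations. Only tuples $\bw$ with distinct entries contribute, and there are at most $(m|\Lambda|)^n$ of them. Lemma \ref{lem:av1} gives \eqref{eq:decor} with $\kappa=(n-1)/\sigma$.
\end{proof}

\subsection{The Minami estimate}

\begin{proof}[Proof of Theorem \ref{thm:minami}]
We write $X$ for $X^\tau_\Lambda$. Since $X(J)-1\le(X(J)-m)_++m\chi_{\{X(J)\ge2\}}$, it suffices by \eqref{eq:ext} to prove
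\begin{equation}\label{eq:two}
\E\big\{X(I)\,\chi_{\{X(J)\ge2\}}\big\}\le C|I|\,|J|\,|\Lambda|^2 .
\end{equation}

\noindent
1. Let $\omega\in\Omega_\Lambda$, $E_j\in I$, and $X(J)\ge2$. Choose real orthonormal eigenvectors $u,v$ with eigenvalues $E_j$ and $E'\in J$. Put $p_w=\langle u,a_wu\rangle$ and
\[
q_w:=q_w(u+iv)=p_w-\langle v,a_wv\rangle+2i\langle u,a_wv\rangle,\qquad D:=\sum_w|q_w| .
\]
With $W=W^{w,y}_j=p_wa_y-p_ya_w$, we have $p_wq_y-p_yq_w=-\langle v,Wv\rangle+2i\langle u,Wv\rangle$. Both $u$ and $v$ lie in the range of $Q=\chi_J(H^\tau_\Lambda)$, so
\[
s_w:=\sum_y|p_wq_y-p_yq_w|\le3\sum_{y\ne w}\|QW^{w,y}_jQ\| .
\]
Since $\sum_yp_y=1$ and $\sum_yq_y=0$, we have $s_w\ge|q_w|$. The triangle inequality also gives $s_w\ge|p_w|D-\|a\|_1|q_w|$. Hence
\begin{equation}\label{eq:lower}
|p_w|\,D\le3(1+\|a\|_1)\sum_{y\ne w}\|QW^{w,y}_jQ\| .
\end{equation}

\noindent
2. Let $\cB^{(1)}$ and $\cB^{(2)}$ be the events of Definition \ref{def:bad} for $n=1$ and $n=2$, with all $\tau_k=\tau$. Let $\sigma$ be the exponent for $n=2$. Choose $R$ so that Proposition \ref{prop:key} holds for both events with $N=2/\sigma$. Then choose $K,R',L_0$ so that Lemma \ref{lem:good} holds for $n=1,2$. The event
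\[
\cB_{w,y}(\delta):=\bigcup_{x\in\Lambda_{R'}(w)}\Big(\cB^{(2)}(x,\{w,y\},\delta)\cup\cB^{(1)}(x,\{w,y\},\delta^\sigma)\Big)
\]
does not depend on $\omega_w,\omega_y$ and has probability at most $C\delta^2$.

Let $0<\delta\le1$ and $D\le\delta$. If $|E_j-E'|\ge\delta^\sigma$, we apply Lemma \ref{lem:good} to $\psi=(u,iv)$. This function solves \eqref{eq:system} with $\bE=(E_j,E')$, and $q_w(\psi)=\re q_w$. If $|E_j-E'|<\delta^\sigma$, we apply the lemma to the scalar function $\psi=u+iv$, which satisfies $|(H^\tau_\Lambda-E_j)\psi|\le\delta^\sigma|\psi|$ pointwise. In both cases we obtain a set $\mathcal G$ with $\sum_{w\in\mathcal G}|p_w|\ge\frac12$ such that $\omega\in\cB_{w,y}(\delta)$ for all $w\in\mathcal G$ and all $y$.

\medskip\noindent
3. As before, $D=0$ occurs only on a null set. Let $Z_{w,y}:=1+\sum_{k\ge0}2^k\chi_{\cB_{w,y}(2^{-k})}$, so that $\E\{Z_{w,y}\}\le C$. If $D>1$, we sum \eqref{eq:lower} over all $w$. If $2^{-k-1}<D\le2^{-k}$, we sum it over the set $\mathcal G$ for $\delta=2^{-k}$. In both cases,
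\[
1\le C\sum_{w\ne y}Z_{w,y}\,\|QW^{w,y}_jQ\| .
\]
Summing over the $j$ with $E_j\in I$ and applying Lemma \ref{lem:av2}, we obtain \eqref{eq:two}.
\end{proof}

\section{Independence of the limit processes: Proof of Theorem \ref{thm:indep}}\label{sec:indep}

We follow Minami's approximation by independent cubes \cite{minami}. The use of a Minami estimate for nested intervals, together with a decorrelation estimate, to reach condition \eqref{eq:sep} is due to Germinet and Klopp \cite{gk}.

Let $\kappa$ be the exponent of Theorem \ref{thm:decor} for $n=2$, and let $\vartheta=1/(1+\kappa)$. Fix $0<\alpha<\vartheta$ and put $\ell=[L^\alpha]$. Choose translates $B_1,\dots,B_{N_L}\subset\Lambda_L$ of $\Lambda_\ell$, at distance more than $2r$ from each other, whose union $\Lambda'$ satisfies $|\Lambda'|/|\Lambda_L|\to1$. Then $H^\tau_{\Lambda'}=\bigoplus_iH^\tau_{B_i}$, and different cubes involve disjoint sets of random variables.

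For an index $\iota=(\tau,k)$ and a function $f$, let $f_L(E):=f(|\Lambda_L|(E-E^k_L))$ and define
\[
\xi^\iota_L(f):=\Tr f_L(H^\tau_{\Lambda_L}),\qquad\eta^\iota_i(f):=\Tr f_L(H^\tau_{B_i}),\qquad\mu^\iota_L(f):=|\Lambda_L|\int f_L\,d\mathcal N^\tau .
\]
Thus $\xi^\iota_L=\xi^\tau_{L,E^k_L}$. Let $\zeta^\iota_L:=\sum_i\eta^\iota_i$. Letting $\Lambda\uparrow\Z^d$ in \eqref{eq:wegner}, for continuous $f$ of compact support, shows that $\mathcal N^\tau$ has a bounded density. So the measures $\mu^\iota_L$ have uniformly bounded densities.

\medskip\noindent
1. We show that, for every integrable Borel function $f$,
\begin{equation}\label{eq:approx}
\E|\xi^\iota_L(f)-\zeta^\iota_L(f)|\to0,\qquad\E\,\zeta^\iota_L(f)-\mu^\iota_L(f)\to0 .
\end{equation}
By \eqref{eq:wegner}, both expressions are bounded by $C\|f\|_1$. The Poisson kernels $f(s)=\im(s-z_0)^{-1}$, $\im z_0>0$, span a dense subspace of $L^1(\R)$, so it suffices to treat them. For such $f$, we have $f_L(E)=|\Lambda_L|^{-1}\im(E-z)^{-1}$ with $z=E^k_L+z_0/|\Lambda_L|$. Let $\ell'=[\sqrt\ell]$. The geometric resolvent identity and \eqref{eq:loc} give, for large $L$, every $p$, and every $\Lambda\supset\Lambda_{\ell'}(x)$,
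\begin{equation}\label{eq:gre}
\E\big|G^\tau_\Lambda(x,x;z)-G^\tau_{\Lambda_{\ell'}(x)}(x,x;z)\big|\le C_p'\,(\ell')^{d-1-p}(\im z)^{-2}.
\end{equation}
For large $p$, the right side tends to zero as $L\to\infty$.

Write $\Tr f_L(H^\tau_\Lambda)=\sum_w\Tr(a_wf_L(H^\tau_\Lambda))$ for $\Lambda=\Lambda_L$ and $\Lambda=\Lambda'$. If $\Lambda_{\ell'+r}(w)\subset\Lambda'$, then by \eqref{eq:gre} the $w$th term of either sum differs from $\Tr(a_wf_L(H^\tau))$ by $o(|\Lambda_L|^{-1})$ in $L^1(\P)$, uniformly in $w$. The number of these $w$ is $(1+o(1))|\Lambda_L|/[\Z^d:\cJ]$. There are $o(|\Lambda_L|)$ other terms, and each is $O(|\Lambda_L|^{-1})$ in $L^1(\P)$ by \eqref{eq:wegner}. Since $\E\Tr(a_wf_L(H^\tau))=[\Z^d:\cJ]\int f_L\,d\mathcal N^\tau$, this proves \eqref{eq:approx}.

\medskip\noindent
2. Fix $s_0>0$, and let $T_i:=\sum_\iota\eta^\iota_i([-s_0,s_0])$. The corresponding energy intervals $I_1,\dots,I_n$ have length $\epsilon=2s_0/|\Lambda_L|$. By \eqref{eq:sep}, they are disjoint for large $L$. We claim that
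\begin{equation}\label{eq:pairs}
\E\{T_i(T_i-1)\}\le C\epsilon^{1+\vartheta}\ell^{2d}.
\end{equation}
Expand the left side over pairs of indices. Theorem \ref{thm:minami} bounds the terms with equal indices by $C\epsilon^2\ell^{2d}$, and Theorem \ref{thm:decor} does the same for the terms with different $\tau$. It remains to consider $X^\tau_{B_i}(I_k)X^\tau_{B_i}(I_l)$ with $k\ne l$. If $\dist(I_k,I_l)\ge\epsilon^\vartheta$, Theorem \ref{thm:decor} bounds its expectation by $C\epsilon^{2-\kappa\vartheta}\ell^{2d}=C\epsilon^{1+\vartheta}\ell^{2d}$. Otherwise both intervals lie in an interval $J$ of length $3\epsilon^\vartheta$. The product is then at most $X^\tau_{B_i}(I_k)(X^\tau_{B_i}(J)-1)$, and Theorem \ref{thm:minami} gives the same bound. This proves \eqref{eq:pairs}. As $N_L\le C(L/\ell)^d$, we conclude from \eqref{eq:pairs} and \eqref{eq:wegner} that
\begin{equation}\label{eq:negligible}
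\sum_i\E\{T_i(T_i-1)\}\le CL^{d(\alpha-\vartheta)}\to0,\qquad\sum_i(\E\,T_i)^2\le C(\ell/L)^d\to0 .
\end{equation}

\noindent
3. Let $f^\iota\ge0$ be bounded Borel functions supported in $[-s_0,s_0]$, and put $Y_i:=\sum_\iota\eta^\iota_i(f^\iota)$. For $x_1,\dots,x_T\in[0,1]$ we have $|1-\prod_j(1-x_j)-\sum_jx_j|\le T(T-1)$. Therefore
\[
\Big|1-e^{-Y_i}-\sum_\iota\eta^\iota_i(1-e^{-f^\iota})\Big|\le T_i(T_i-1),\qquad0\le1-e^{-Y_i}\le T_i .
\]
The $Y_i$ are independent. By \eqref{eq:negligible},
\[
\log\E\,e^{-\sum_iY_i}=-\sum_i\E\{1-e^{-Y_i}\}+o(1)=-\sum_\iota\E\,\zeta^\iota_L(1-e^{-f^\iota})+o(1).
\]
Together with \eqref{eq:approx}, this gives
\begin{equation}\label{eq:laplace}
\E\exp\Big(-\sum_\iota\xi^\iota_L(f^\iota)\Big)-\prod_\iota\exp\big(-\mu^\iota_L(1-e^{-f^\iota})\big)\to0 .
\end{equation}
The product is the joint Laplace functional of independent Poisson processes with intensities $\mu^\iota_L$. Every sequence $L\to\infty$ has a subsequence along which the densities of all the $\mu^\iota_L$ converge weak-$*$ in $L^\infty(\R)$. Along it, \eqref{eq:laplace} gives joint convergence to independent Poisson processes, and also joint convergence of the numbers of points in bounded intervals. Under the last hypothesis of the theorem, $\mu^\iota_L(I)\to n^\tau(E^k)|I|$ for every bounded interval $I$, so no subsequence is needed. \qed

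\section{Eigenvalue multiplicity}\label{sec:mult}

In \cite{hks} the multiplicity of the localized eigenvalues is bounded by the rank of the perturbation. With Theorems \ref{thm:decor} and \ref{thm:minami}, the argument of Klein and Molchanov \cite{km} gives its exact value.

\begin{thm}\label{thm:mult}
Let $U\subset\R$ be a set on which, almost surely, every eigenfunction of $H^\omega$ decays faster than any power. Then, almost surely, each eigenvalue of $H^\omega$ in $U$ is an eigenvalue of exactly one $H^\tau$ and is simple for that operator. Its multiplicity for $H^\omega$ is therefore $m_\tau$. In particular, the eigenvalues in $U$ of a scalar model are simple.
\end{thm}

\begin{proof}
Let $\tilde H=\bigoplus_{\tau\in\mathcal T}H^\tau$, with one copy of each summand. If the conclusion fails, $\tilde H$ has two orthonormal, rapidly decaying eigenfunctions with the same eigenvalue $E$. For all large $L$, their restrictions to $\Lambda_L$ span a two-dimensional space on which $\|(\tilde H_{\Lambda_L}-E)\varphi\|\le L^{-3d}\|\varphi\|$. So $\tilde H_{\Lambda_L}$ has at least two eigenvalues within $L^{-3d}$ of $E$.

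Choose $O(L^{3d})$ intervals of length $4L^{-3d}$ such that every interval $[E-L^{-3d},E+L^{-3d}]$ with $|E|\le E_*$ lies in one of them. By Theorems \ref{thm:decor} and \ref{thm:minami}, the probability that one of these intervals contains two eigenvalues of $\tilde H_{\Lambda_L}$ is $O(L^{3d}L^{-6d}L^{2d})=O(L^{-d})$. The probability that this happens for all large $L$ is zero.
\end{proof}

\end{document}
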